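\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\DeclareMathOperator{\dv}{div}
\def\p{\partial}
\def\ls{\lesssim}
\def\R{\mathbb R}
\def\A{\mathcal A}
\def\G{\mathcal G}
\def\T{\mathcal T}
\def\V{\mathcal V}
\def\C{\mathcal C}
\def\Q{\mathcal P}
\def\na{\nabla_{\mathcal A}}
\def\Ga{\Gamma}
\def\ve{\varepsilon}
\def\vr{\varrho}
\newcommand{\wn}[1]{\llbracket #1\rrbracket}

\title[Non-resistive fluids in non-convex domains]{Stability of a uniform magnetic field in 3D incompressible magneto-micropolar fluids without magnetic and angular viscosity in non-convex bounded domains}
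\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the 3D incompressible magneto-micropolar equations with neither magnetic diffusion nor angular viscosity, including the viscous non-resistive MHD equations, in a bounded domain with a no-slip wall. A uniform magnetic field must be tangent to such a wall somewhere, and the methods developed for a strip then fail. We prove that the uniform field is globally stable under small smooth frozen-in perturbations in a class of domains that need not be convex. The class contains spherical shells, round solid tori with axis along the field, and their small deformations. In two dimensions it contains every smooth bounded domain, for almost every direction of the field. The magnetic perturbation decays in $L^2$ like $t^{-5/4+}$ and the velocity gradient is in $L^1_tL^\infty_x$. In a spherical shell the exponent $5/4$ is optimal, and there are arbitrarily small data whose magnetic field converges uniformly but is unbounded in $H^3$.
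\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^3$ be a smooth bounded domain, and let $\mu>0$, $\zeta\ge0$. The subject of this paper is the initial-boundary value problem
\begin{equation}\label{euler}
\begin{aligned}
\p_t\tilde u+\tilde u\cdot\nabla\tilde u+\nabla\tilde p&=(\mu+\zeta)\Delta\tilde u+\tilde b\cdot\nabla\tilde b+\zeta\nabla\times\tilde w,\\
\p_t\tilde b+\tilde u\cdot\nabla\tilde b&=\tilde b\cdot\nabla\tilde u,\\
\p_t\tilde w+\tilde u\cdot\nabla\tilde w+2\zeta\tilde w&=\zeta\nabla\times\tilde u,\\
\dv\tilde u=\dv\tilde b&=0,\qquad \tilde u|_{\p\Omega}=0,
\end{aligned}
\end{equation}
near the steady state $(\tilde u,\tilde b,\tilde w)=(0,e_3,0)$. The unknowns are the velocity, the magnetic field, the angular velocity and the total pressure of a conducting micropolar fluid \cite{AS,E}. When $\zeta=0$ we set $\tilde w=0$, and \eqref{euler} is the viscous non-resistive MHD system.

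The stabilizing effect of a background field is well understood in flat geometries. For MHD we refer to \cite{AZ,DZ,LXZ,RWXZ,XZ} for the whole space, to \cite{PZZ} for the torus, and to \cite{JKRWZ,RXZ} for the half-plane and the planar strip. Tan and Wang \cite{TW} treated a vertical field in $\R^2\times(0,1)$ by the two-tier energy method of Guo and Tice \cite{GT}. They obtained uniform bounds in high Sobolev norms and almost exponential decay. See \cite{JJ} for the underlying mechanism. For magneto-micropolar fluids in the strip, the compressible case is due to Feng, Hong and Zhu \cite{FHZ}. The incompressible case is due to Feng, Hong, Wu and Zhao \cite{FHWZ} and to Zhao \cite{Z}, who allows any transversal field. The problem in $\R^2$ is solved in \cite{ADT}.

Tan and Wang identified curved boundaries, and bounded domains in particular, as the ultimate aim of this line of work \cite[Section 2]{TW}. The same problem is left open in \cite[Remark 2.2]{FHWZ}. We know of no published global stability result for \eqref{euler} in a bounded domain, even with $\zeta=0$ or in two dimensions.

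There are two new obstacles. First, the damping of normal derivatives degenerates where the field is tangent to the wall. Second, in a non-convex domain a field line can touch the wall and continue into the fluid. In solar physics such a contact is called a bald patch, and it is regarded as a site of current sheet formation \cite{TPD}. We show that the second obstacle does destroy the uniform Sobolev bounds and the fast decay on which the two-tier method rests. We also show that global regularity and asymptotic stability survive.

\subsection{Reformulation}
As in \cite{TW,Z}, we take initial fields that are frozen-in deformations of $e_3$. That is, $\tilde b_0\circ X_0=\p_3X_0$, where $X_0=x+\eta_0$ preserves volume and $\eta_0=0$ on $\p\Omega$. The choice $\tilde b_0=e_3$ made in \cite{FHWZ} is the case $\eta_0=0$. Let $X=x+\eta$ be the flow of $\tilde u$ starting from $X_0$, and put
\[
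\A=(\nabla X)^{-\mathrm T},\qquad \na=\A\nabla,\qquad (u,w,p)=(\tilde u,\tilde w,\tilde p)\circ X,\qquad q=\na p .
\]
The operators $\dv_\A$ and $\Delta_\A$ are built from $\na$. Then $\tilde b\circ X=e_3+\p_3\eta$, and \eqref{euler} becomes
\begin{equation}\label{lag}
\begin{aligned}
\eta_t&=u,\\
u_t-(\mu+\zeta)\Delta_\A u-\zeta\na\times w+q&=\p_3^2\eta,\\
w_t+2\zeta w&=\zeta\na\times u,\\
\det\nabla X=1,\qquad \eta|_{\p\Omega}&=0 .
\end{aligned}
\end{equation}
We normalize $\int_\Omega p=0$. The constraint gives $\p_j\A_{ij}=0$ and $\dv_\A u=\dv_\A\p_3\eta=0$.

\subsection{Reduction}
Let $\nu=\mu+\zeta/2$. Substituting the third equation of \eqref{lag} into the second gives
\begin{equation}\label{red}
u_t+\tfrac12\na\times w_t-\nu\Delta_\A u+q=\p_3^2\eta .
\end{equation}
The following heuristic explains the exponents in this paper. For large times one expects \eqref{red} to behave like $-\nu\Delta\eta_t+\nabla p=\p_3^2\eta$. The integral $\int_0^\infty\eta\,dt$ then solves a Stokes problem in which $\Delta$ is replaced by $\p_3^2$. Apart from the pressure, this is a family of two-point problems on the vertical chords of $\Omega$. The length of the chords jumps across the vertical surface through a bald patch, and so does the solution.

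At time $t$ the jump is spread over a layer of width $t^{-1/2}$, where $\eta$ and $\p_3\eta$ have size $t^{-1}$. This predicts $\|\p_3\eta\|_{L^2}\approx t^{-5/4}$. A related steady layer is known in resistive flow between spheres \cite{DCJ}. Where the layer meets the wall there is a second scale, $t^{-1}$ in the normal direction. If the whole $L^2$ norm could concentrate at that scale, $\|\nabla u\|_{L^\infty}$ would be of size $t^{-1}$, which is not integrable. The main point of the proof is to exclude this concentration.

Section 2 states the results. Section 3 contains the geometry and the linear theory, and Section 4 introduces the weighted norms. Sections 5, 6 and 7 estimate the tangential derivatives, the normal derivatives and the lowest-order norms. Section 8 completes the proofs.

\section{Results and Ideas}

We also allow $\Omega$ to be a smooth bounded domain in $(\R/\mathbb Z)\times\R^2$, periodic in $x_1$. This changes nothing in the proofs, and we write $\R^3$ for the ambient space in both cases. The outer normal is $n$, and $\|\cdot\|$ is the $L^2$ norm. Implicit constants do not depend on time or on the solution.

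\begin{definition}
A vector field $Y$ on $\R^3$, bounded with all its derivatives, is \emph{projectable} if $Y_1$ and $Y_2$ do not depend on $x_3$. The domain $\Omega$ is \emph{admissible} if
\begin{itemize}
\item[(H1)] some projectable field satisfies $Y\cdot n<0$ on $\p\Omega$;
\item[(H2)] for each $x\in\overline\Omega$, some projectable field is tangent to $\p\Omega$ and has $(Y_1,Y_2)(x)\ne0$.
\end{itemize}
\end{definition}

Smooth data $(\eta_0,u_0,w_0)$ are called \emph{compatible} if $\det(I+\nabla\eta_0)=1$, $\dv_{\A}u_0=0$ at $t=0$, and all $\p_t^j\eta|_{t=0}$ computed from \eqref{lag} vanish on $\p\Omega$.

\begin{theorem}\label{main}
Let $\Omega$ be admissible, $\mu>0$, $\zeta\ge0$, $\vartheta>0$ and $\kappa=1/2000$. There are $m\in\mathbb N$ and $\ve_0>0$ with the following property. For smooth compatible data with $\ve=\|(\eta_0,u_0,w_0)\|_{H^m}\le\ve_0$, problem \eqref{lag} has a unique global smooth solution, and for all $t\ge0$
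\begin{align}
\|\nabla\eta\|+(1+t)^{1/2}\|\p_3\eta\|+(1+t)\|(\nabla u,w)\|&\ls\ve(1+t)^{-3/4+\vartheta},\label{L2}\\
\|\nabla\eta\|_{L^\infty}+(1+t)^{1/2}\|\p_3\eta\|_{L^\infty}+(1+t)\|(\nabla u,w)\|_{L^\infty}&\ls\ve(1+t)^{-\kappa}.\label{Linf}
\end{align}
\end{theorem}

By \eqref{Linf}, $X(t)$ is a uniformly bi-Lipschitz diffeomorphism of $\overline\Omega$. Hence \eqref{euler} has a global smooth solution, and $\tilde b-e_3$, $\nabla\tilde u$, $\tilde w$ obey the bounds stated for $\p_3\eta$, $\nabla u$, $w$.

\begin{theorem}\label{sharp}
Let $\Omega=\{1<|x|<2\}$, $\mu>0$, $\zeta\ge0$ and $\vartheta>0$. There are smooth compatible data, arbitrarily small in any prescribed $H^m$, whose solution is global and satisfies
\[
\int_0^\infty\|\tilde b-e_3\|_{H^{1/2}}\,dt=\infty,\qquad \sup_{t>0}\|\tilde b\|_{H^3}=\infty,\qquad \sup_{t>0}\,t^{5/4+\vartheta}\|\tilde b-e_3\|=\infty .
\]
\end{theorem}

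\begin{remark}
By Lemma \ref{geo}, $\Omega$ is admissible if every vertical line is tangent to $\p\Omega$ at most once and every such contact is nondegenerate. This condition is stable under small smooth deformations and requires no symmetry or convexity. It holds for spherical shells and for round solid tori with vertical axis. It also holds for a positively curved container from which finitely many positively curved obstacles with disjoint closed shadows are removed.
\end{remark}

\begin{remark}
Let $D\subset\R^2$ be any smooth bounded domain. The duct $(\R/\mathbb Z)\times D$ is admissible for an open set of orientations of $D$ of full measure. Taking planar data independent of $x_1$, we obtain the two-dimensional version of Theorem \ref{main} in every smooth bounded domain, for almost every direction of the field.
\end{remark}

\begin{remark}
We do not cover all three-dimensional domains. Condition (H2) fails when the outline of $\Omega$, seen along the field, has a cusp or a crossing. We also do not treat initial fields that are not frozen-in deformations of $e_3$.
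\end{remark}

The proof has three ingredients. The first is a regularity estimate for the Stokes operator built on $\lambda\Delta+\p_3^2$, uniform as $\lambda\to0$. For real $\lambda$ we obtain half a derivative by adapting Savar\'e's one-sided translations \cite{S}. We translate along the field in (H1), whose flow preserves vertical lines. This yields the decay rate. The three lines theorem carries a fraction of this regularity to complex $\lambda$, and that fraction excludes concentration at the wall.

The second ingredient is an energy scheme in which high norms are allowed to grow at prescribed rates. We use conormal derivatives as in \cite{MR}, but with three different prices. Up to small powers, a derivative along a field from (H2) is free, any other tangential derivative costs $t^{1/2}$, and a normal derivative costs $t$. Normal derivatives are recovered from an ODE system in time, as in \cite{FHZ,FHWZ,TW,Z}. Here its damping coefficient is $n_3^2$, which vanishes at the tangencies.

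The third ingredient is a null structure. In suitable charts only one direction is fast, and the largest products of fast derivatives cancel. With the prices above, the leading remaining terms are exactly critical. The gain from the first ingredient makes them subcritical.

\section{Preliminaries}

\subsection{Admissible Domains}
Let $\Sigma=\{x\in\p\Omega:n_3=0\}$ and $\pi(x)=(x_1,x_2)$. Consider the condition
\begin{equation}\label{star}
\text{any two points of $\Sigma$ on the same vertical line have the same outer normal.}
\end{equation}

\begin{lemma}\label{geo}
The domain $\Omega$ is admissible in each of the following cases.
\begin{itemize}
\item[(a)] $\pi$ is injective on $\Sigma$, and the second fundamental form satisfies $\mathrm{II}(e_3,e_3)\ne0$ on $\Sigma$.
\item[(b)] $\Omega$ is invariant under rotations about the $x_3$-axis, and \eqref{star} holds.
\item[(c)] $\Omega=(\R/\mathbb Z)\times D$, and \eqref{star} holds.
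\end{itemize}
In case {\rm(c)}, condition \eqref{star} holds for all rotations of $D$ outside a closed null set.
\end{lemma}

\begin{proof}
In all cases \eqref{star} holds. For $x\in\Sigma$, the constant vector $-n(x)$ then points inward at all points of $\Sigma$ lying over a neighborhood of $\pi(x)$. A partition of unity in $(x_1,x_2)$ gives a horizontal field $Y'(x_1,x_2)$ with $Y'\cdot n<0$ on $\Sigma$. Extend $n_3$ smoothly. For large $C$ the field $Y'-Cn_3e_3$ satisfies (H1).

In case (a), $n_3$ vanishes simply on the smooth curve $\Sigma$. The projection $\pi(\Sigma)$ is an embedded curve, with normal $(n_1,n_2)$. If $Y'(x_1,x_2)$ is tangent to $\pi(\Sigma)$, then $Y_3=-Y'\cdot n/n_3$ is smooth on $\p\Omega$, and $Y'+Y_3e_3$ is tangent to $\p\Omega$. This gives (H2). In case (b), use $x_1\p_2-x_2\p_1$ off the axis. Near the axis, which misses $\Sigma$, use the same lifting. In case (c), use $\p_1$.

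Finally, \eqref{star} fails for a duct only if the field is parallel to a line touching $\p D$ at two points with opposite normals. Such directions are critical values of $(x,x')\mapsto(x-x')/|x-x'|$ on pairs of distinct points of $\p D$. They form a null set by Sard's theorem. The set is closed because points with opposite normals stay a positive distance apart.
\end{proof}

From now on $\Omega$ is admissible. We straighten the fields in (H2), first in the horizontal variables and then in $x_3$. This covers $\overline\Omega$ by finitely many \emph{adapted charts} $(y_1,y_2,y_3)$ with the following properties. The functions $y_1,y_2$ depend only on $(x_1,x_2)$, so that $\p_{y_3}$ is a positive multiple of $\p_3$. The field $\p_{y_2}$ is a projectable tangent field. In particular, $\Omega$ is invariant in $y_2$ within the chart.

\subsection{The Stokes System and the Divergence Equation}
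Functions in $H_0^1(\Omega)$ are extended by zero. Integration along vertical lines gives
\begin{equation}\label{poin}
\|v\|\ls\|\p_3v\|
\end{equation}
for $v$ supported in $\overline\Omega$. The same holds in $H^s(\R^3)$ and in Besov spaces.

Let $\V=\{\psi\in H^1_0(\Omega):\dv\psi=0\}$, with inner product $\langle\phi,\psi\rangle_\V=\int\nabla\phi:\nabla\psi$. Let $\Pi:H_0^1\to\V$ be the orthogonal projection. Define $S:L^2\to\V$ and $A:\V\to\V$ by
\[
\langle SF,\psi\rangle_\V=\int F\cdot\p_3\psi,\qquad A=S\p_3 .
\]
The operator $A$ is self-adjoint, $0\le A\le1$, and $\|A^{1/2}\phi\|_\V=\|\p_3\phi\|$. By Stokes regularity \cite{Ga} and interpolation, $S:H^r\to H^{1+r}$ and $\Pi:H^{1+r}\cap H_0^1\to H^{1+r}$ are bounded for $0\le r<1/2$.

For $g\in H_0^1(\Omega)$ of mean zero, Bogovskii's operator \cite[Section III.3]{Ga} gives $Bg\in H_0^2(\Omega)$ with $\dv Bg=g$ and
\begin{equation}\label{bog}
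\|Bg\|_{H^1}\ls\|g\|,\qquad\|Bg\|_{H^2}\ls\|g\|_{H^1},\qquad\|\p_3Bg\|_{H^1}\ls\|g\|+\|\p_3g\|.
\end{equation}
For the last bound, recall that $Bg$ is a finite sum of integrals
\[
\int g_i(x')(x-x')\int_1^\infty\chi_i\big(x'+\tau(x-x')\big)\tau^2\,d\tau\,dx' .
\]
Here $\chi_i\in C_c^\infty$, and $g_i$ is a smooth multiple of $g$ plus a smooth finite-rank term. The commutator of $\p_3$ with this integral is the same integral with $\p_3\chi_i$ in place of $\chi_i$, which is again bounded from $L^2$ to $H^1$.

\subsection{Uniform Estimates for the Degenerate Stokes Resolvent}
Put $J_\lambda\phi=(\p_3\phi,\sqrt\lambda\,\nabla\phi)$. For $\lambda\ne0$ with $|\arg\lambda|\le3\pi/4$ and $F\in L^2(\R^3)$, let $\theta$ in the complexification of $\V$ solve
\[
\int J_\lambda\theta\cdot J_\lambda\phi=\int F\cdot J_\lambda\phi\qquad(\phi\in\V),
\]
where the dot product is bilinear. Set $P_\lambda F=J_\lambda\theta$. By the Lax--Milgram theorem, $P_\lambda$ is uniformly bounded on $L^2$ and holomorphic in $\lambda$. For $\lambda>0$ it is the orthogonal projection onto $J_\lambda\V$. Let $P_0$ be the orthogonal projection onto the closure of $J_0\V$. Fix $\sigma=1/20$.

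\begin{lemma}\label{res}
Uniformly in $\lambda\ge0$, the operator $P_\lambda$ is bounded from $B^{1/2}_{2,1}(\R^3)$ to $B^{1/2}_{2,\infty}(\R^3)$, and on $H^s(\R^3)$ for each $0\le s<1/2$. Uniformly in $|\arg\lambda|\le2\pi/3$, it is bounded on $H^\sigma(\R^3)$.
\end{lemma}

\begin{proof}
{\bf Step 1.} Let $\lambda\ge0$ and $P=P_\lambda$. Let $Y$ be as in (H1), with flow $\Phi_\tau$, and consider the unitary group $U_\tau f=(\det\nabla\Phi_{-\tau})^{1/2}f\circ\Phi_{-\tau}$. For $\phi\in\V$ and $0<\tau\le1$, put
\[
\phi_\tau=\Big(\frac{\nabla\Phi_\tau\,\phi}{\det\nabla\Phi_\tau}\Big)\circ\Phi_{-\tau}.
\]
This field is divergence-free and supported in $\Phi_\tau(\overline\Omega)\subset\overline\Omega$, so $\phi_\tau\in\V$. Since $\Phi_\tau$ maps vertical lines to vertical lines, the chain rule and \eqref{poin} give $\|J_\lambda\phi_\tau-U_\tau J_\lambda\phi\|\ls\tau\|J_\lambda\phi\|$, uniformly in $\lambda$. Hence $\|(1-P)U_\tau P\|\ls\tau$. For $v=PF$ and $a^2=\|F\|\|F\|_{H^1}$ we obtain
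\[
\|U_\tau v-v\|^2=2\operatorname{Re}\langle F,P(v-U_\tau v)\rangle=2\operatorname{Re}\langle F-U_{-\tau}F,v\rangle+O(\tau\|F\|^2)\ls\tau a^2 .
\]

{\bf Step 2.} The average $v_\tau=\tau^{-1}\int_0^\tau U_{\tau'}v\,d\tau'$ satisfies $(Y+\frac12\dv Y)v_\tau=\tau^{-1}(v-U_\tau v)$. Therefore $\|v-v_\tau\|\ls\tau^{1/2}a$ and $\|Yv_\tau\|\ls\tau^{-1/2}a$. Let $\Delta_j$, $j\ge0$, be the inhomogeneous Littlewood--Paley projections. The choice $\tau=2^{-j}$ gives $\|\Delta_jYv\|\ls2^{j/2}a$.

For small $c>0$ the fields $Y+ce_i$ also satisfy (H1). Subtracting, we get $\|\Delta_j\nabla v\|\ls2^{j/2}a$. Applying this with $\Delta_kF$ in place of $F$ gives
\begin{equation}\label{dy}
\|\Delta_jP_\lambda\Delta_k\|_{L^2\to L^2}\ls\min\{1,2^{-(j-k)/2}\}.
\end{equation}
The assertions for $\lambda\ge0$ follow by summation.

{\bf Step 3.} For $j\ge k$, the function $\lambda\mapsto\Delta_jP_\lambda\Delta_k$ is bounded and holomorphic on $|\arg\lambda|\le3\pi/4$, and it obeys \eqref{dy} on the positive axis. The three lines theorem in $\log\lambda$ gives $\|\Delta_jP_\lambda\Delta_k\|\ls2^{-(j-k)/18}$ for $|\arg\lambda|\le2\pi/3$. Since $\sigma<1/18$, the last assertion follows.
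\end{proof}

Throughout the paper we write
\[
h=h(t)=(1+t)^{-1/2},\qquad N(v)=\|\p_3v\|+h\|\nabla v\|.
\]

\begin{lemma}\label{semi}
For $t\ge0$, $0\le s<1/2$ and $g\in\V$,
\begin{align*}
N(e^{-tA}SF)&\ls h^{2+s}\|F\|_{H^s},&\|\nabla e^{-tA}SF\|_{H^\sigma}&\ls h^{1+s-\sigma}\|F\|_{H^s}\quad(s\ge\sigma),\\
N(Ae^{-tA}g)&\ls h^3\|\nabla g\|,&\|\nabla Ae^{-tA}g\|_{H^\sigma}&\ls h^2\|\nabla g\|_{H^\sigma}.
\end{align*}
\end{lemma}

\begin{proof}
Let $k\in\{0,1\}$. The spectral theorem gives $N(A^ke^{-tA}g)\ls h^{2k+1}\|\nabla g\|$. Next, $\sqrt\lambda\,J_\lambda(\lambda+A)^{-1}g=P_\lambda(0,\nabla g)$. By Lemma \ref{res}, $\lambda(\lambda+A)^{-1}$ is therefore bounded on $\V\cap H^{1+\sigma}$ for $|\arg\lambda|\le2\pi/3$. So $e^{-tA}$ is a bounded analytic semigroup on this space, with bounded generator, and $\|\nabla A^ke^{-tA}g\|_{H^\sigma}\ls h^{2k}\|\nabla g\|_{H^\sigma}$. This proves the second line.

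For the first line write $SF=(h^2+A)\theta$, so that $J_{h^2}\theta=P_{h^2}(F,0)$. Lemma \ref{res} and \eqref{poin} give $\|\theta\|_{H^s}+h\|\theta\|_{H^{1+s}}\ls\|F\|_{H^s}$. By interpolation, $\|\nabla\theta\|_{H^r}\ls h^{s-r-1}\|F\|_{H^s}$ for $0\le r\le s$. Now apply the preceding bounds with $g=\theta$.
\end{proof}

\subsection{Local Well-posedness}\label{loc}
We use the following standard facts (cf.\ \cite{FHWZ,TW,Z}). They come from the regularity theory of the nonstationary Stokes system and from transport estimates, and they do not depend on the shape of the smooth domain.
\begin{itemize}
\item[(i)] Small smooth compatible data generate a unique maximal smooth solution.
\item[(ii)] For each $k$ there is $m$ such that, for each $T_0$ and all small $\ve$, the solution exists on $[0,T_0]$ with $C^k$ norm at most $C(T_0)\ve$. The same holds for zero data and a force $\ve f$, where $f$ is smooth and vanishes near the initial time.
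\item[(iii)] The solution can be continued as long as $\|\eta\|_{H^3}+\|(u,w)\|_{H^2}$ stays bounded.
\end{itemize}
For (iii), note that the bound controls $(\tilde u,\tilde b,\tilde w)$ in $L^\infty_tH^2$. The force in the Stokes system for $\tilde u$ is then in $L^\infty_tH^1$, with time derivative in $L^\infty_tH^{-1}$. Hence $\tilde u\in L^2_tH^3$ and $\nabla\tilde u\in L^1_tL^\infty$, and the usual estimates propagate all higher norms.

\section{Weighted Norms and a Gain at the Wall}

Recall that $\kappa=\sigma/100$. Fix $\delta>0$, small compared with $\kappa$ and $\vartheta$. In exponents, $C\delta$ denotes a multiple of $\delta$ by an absolute constant, and we may assume $C\delta\le\kappa/10$. Fix an even integer $K\ge20/\delta$ and put
\[
\gamma=\tfrac32-\delta,\qquad d=2+2\delta,\qquad K_0=K,\quad K_1=K-5,\quad K_2=K/2+10 .
\]
We use three kinds of vector fields, called \emph{letters}, each with a weight $\omega$:
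\begin{itemize}
\item finitely many fields $Z$ generating the $C^\infty(\overline\Omega)$-module of fields tangent to $\p\Omega$, with $\omega=1+\delta$;
\item the finitely many projectable tangent fields $Y$ of the adapted charts, with $\omega=\delta$;
\item the field $\T=(1+t)\p_t=h^{-2}\p_t$, with $\omega=\delta/2$.
\end{itemize}
For a word $\alpha$, let $\Ga^\alpha$ be the product of its letters, $|\alpha|$ its length and $\omega(\alpha)$ its total weight. For $T\ge1$, let $\langle\cdot\rangle$ be the root mean square over $t\in[T/2,T]$. On this interval $h\approx h(T)$. Define
\[
\wn f_k=\sum_{|\alpha|\le k}h(T)^{\omega(\alpha)}\langle\|\Ga^\alpha f\|\rangle,\qquad|f|_k=\sum_{|\alpha|\le k}h(T)^{\omega(\alpha)}\sup_{\Omega\times[T/2,T]}|\Ga^\alpha f| .
\]

\medskip\noindent{\bf A priori assumption.} Let the solution be smooth on $[0,T_*]$. Let $\G$ be the least constant such that, for $1\le T\le T_*$, $h=h(T)$ and $j=0,1,2$,
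\begin{gather}
\wn{\nabla^j\p_3\eta}_{K_j}+h\wn{\nabla^{j+1}\eta}_{K_j}+\wn{(\nabla^{j+1}u,\nabla^jw)}_{K_j}\le\G h^{\gamma+1-jd},\label{B1}\\
\langle\|\nabla\eta\|_{H^\sigma}\rangle\le\G h^{\gamma-\sigma},\qquad\langle\|\p_3^2\eta\|\rangle\le\G h^{\gamma-2\delta}.\label{B2}
\end{gather}
In Sections 4--7 we assume that $\G$ is small. The bounds on $u$ and $w$ in \eqref{B1} are deliberately weak. They are needed only for the longest words.
\medskip

With $c$ denoting smooth coefficients, the commutation rules are
\begin{equation}\label{comm}
[\nabla,Y]=c\nabla,\quad[\nabla,Z]=c\nabla,\quad[\p_3,Y]=c\p_3,\quad[\p_3,Z]=c\nabla,\quad\T\p_t=\p_t(\T-1).
\end{equation}
Deleting a letter improves a bound by $h^\omega$. In \eqref{B1}, replacing $\p_3$ by $\nabla$ loses $h^{-1}$, but this happens only when a $Z$ is deleted. So words can be moved across $\nabla$ and $\p_3$ in \eqref{B1}, with errors that are smaller by $h^\delta$. We also have
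\begin{equation}\label{prod}
\wn{fg}_k\ls|f|_{k/2}\wn g_k+\wn f_k|g|_{k/2}.
\end{equation}

\begin{lemma}
For smooth $f$, $0\le k\le l$, $v\in H_0^1(\Omega)$ and $t\in[T/2,T]$,
\begin{align}
\wn f_k&\ls\wn f_0^{1-k/l}\wn f_l^{k/l},\label{int}\\
|f|_k&\ls h^{-1/2-2\delta}\wn f_{k+4}^{1/2}\wn{(f,\nabla f)}_k^{1/2},\label{emb}\\
\|f(t)v\|&\ls h^{-1/2-4\delta}\wn f_3\,N(v).\label{mul}
\end{align}
\end{lemma}

\begin{proof}
For a spatial letter we integrate by parts, and for $\T$ we use interpolation on an interval. This gives $\wn f_k^2\ls\wn f_{k-1}\wn f_{k+1}$, and \eqref{int} follows.

For the other two bounds, localize to an adapted chart. Choose coordinates $(r,\tau)$ in the $(y_1,y_3)$-plane in which the boundary, if present, is $r=0$. Then $\p_\tau$ is a combination of the fields $Z$.

It suffices to prove \eqref{emb} for $k=0$. Extend $f$ in the variable $\log(1+t)$ by a higher-order reflection. Take the Fourier transform in $(\tau,y_2,\log(1+t))$, with dual variable $\xi$, and put $\Lambda=1+|(h^{1+\delta}\xi_1,h^\delta\xi_2,h^{\delta/2}\xi_3)|$. Then
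\[
|f|\ls\int\|\hat f\|_{L^2_r}^{1/2}\|\p_r\hat f\|_{L^2_r}^{1/2}\,d\xi\ls\Big(\int\Lambda^{-4}d\xi\Big)^{1/2}\|\Lambda^4\hat f\|^{1/2}\|\p_r\hat f\|^{1/2},
\]
which gives \eqref{emb}.

For \eqref{mul}, fix $y_2$ and let $N'=\|v\|+\|\p_{y_3}v\|+h\|\p_{y_1}v\|$, with norms taken in the $(y_1,y_3)$-plane. Rescaling $y_1$ in the embedding $H^1(\R^2)\subset L^\ell$ gives $\|v\|_{L^\ell}\ls h^{-1/2}N'$ for $2\le\ell<\infty$. With $\ell=1/\delta$ it follows that
\[
\sup_r\|v\|_{L^\ell_\tau}\ls\|v\|_{L^{2\ell-2}}^{1-\delta}\|\nabla v\|^\delta\ls h^{-1/2-\delta/2}N'.
\]
Let $1/\ell'=1/2-\delta$. The one-dimensional Sobolev inequalities in $\tau$, $y_2$ and $t$ give
\[
\sup_{t,y_2}\|f\|_{L^2_rL^{\ell'}_\tau}\ls h^{-3\delta}\wn f_3 .
\]
Now use H\"older's inequality, integrate in $y_2$, and apply \eqref{poin}.
\end{proof}

The next lemma converts the $H^\sigma$ bound in \eqref{B2} into a gain over the critical exponents.

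\begin{lemma}\label{gain}
For $j=0,1,2$,
\begin{equation}\label{G1}
\wn{(\nabla^{j+1}u,\nabla^jw)}_{K_j-1}\ls\G h^{\gamma+2-jd-\delta/2}.
\end{equation}
Moreover,
\begin{gather}
h\wn{\nabla^2\eta}_{K_2}+\wn{\nabla\p_3\eta}_{K_2}+h^{-1}\wn{(\nabla^2u,\nabla w)}_{K_2}+h^{-2}\wn{\nabla\p_3u}_{K_2}\ls\G h^{1/2+4\kappa},\label{G2}\\
|\nabla\eta|_{K_2}+h^{-1}|\p_3\eta|_{K_2}+h^2|\nabla^2\eta|_{K_2}+h^{-2}|(\nabla u,w)|_{K_2}+|(\nabla^2u,\nabla w)|_{K_2-1}\ls\G h^{4\kappa},\label{G3}
\end{gather}
and for $|\beta|\le K/2+2$ and $v\in H_0^1$,
\begin{equation}\label{G4}
N\big((\nabla\Ga^\beta\eta)v\big)\ls\G h^{3\kappa-\omega(\beta)}N(v).
\end{equation}
\end{lemma}

\begin{proof}
Interpolate $\nabla\eta$ between $H^\sigma$ and $H^2$, with exponent $1/(2-\sigma)>1/2$ on the first norm. By \eqref{B1} and \eqref{B2},
\[
\langle\|\eta\|_{H^2}\rangle\ls\G h^{-1/2+\sigma/2-C\delta}.
\]
Since $\eta=0$ on $\p\Omega$, integration by parts gives
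\[
\int_\Omega\big(|\nabla\p_3\eta|^2-\Delta\eta\cdot\p_3^2\eta\big)=\int_{\p\Omega}n_3\p_n\eta\cdot(n_i\p_3-n_3\p_i)(n_i\p_n\eta).
\]
The fields $n_i\p_3-n_3\p_i$ are tangential, so the right side is $O(\int_{\p\Omega}|\p_n\eta|^2)$ (cf.\ \cite[Chapter 3]{Gr}). By the trace inequality, $\|\nabla\p_3\eta\|^2\ls\|\eta\|_{H^2}(\|\p_3^2\eta\|+\|\nabla\eta\|)$. Hence $\wn{\nabla\p_3\eta}_0\ls\G h^{1/2+\sigma/4-C\delta}$. Since $K_2+6\le\frac35K_1$, \eqref{int} yields
\[
\wn{\nabla^2\eta}_{K_2+6}\ls\G h^{-1/2+\sigma/5-C\delta},\qquad\wn{\nabla\p_3\eta}_{K_2+6}\ls\G h^{1/2+\sigma/10-C\delta}.
\]

As $u=h^2\T\eta$, every bound on $\eta$ gives a bound on $u$ with one letter less and an extra factor $h^{2-\delta/2}$. This proves \eqref{G1} and \eqref{G2} for $\eta$ and $u$. Inequality \eqref{emb} halves the gains. Since $\sigma/20=5\kappa$, it gives \eqref{G3} for $\eta$ and $u$, with gain $\sigma/10-C\delta$ except for $\p_3\eta$.

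If $\zeta>0$, then $w=\frac12\na\times u-\frac1{2\zeta}h^2\T w$. By \eqref{B1} and \eqref{prod} this gives \eqref{G1} for $w$. For $j=2$ we put $\nabla\eta$, $\nabla^2\eta$ and $\nabla u$ in $L^\infty$. The same identity gives $\wn{\nabla w}_{K_2+5}\ls\G h^{3/2+\sigma/10-C\delta}$, and then \eqref{emb} gives \eqref{G3} for $w$.

Finally, for $f=\nabla\Ga^\beta\eta$, inequality \eqref{mul} gives
\[
N(fv)\ls\big(|f|_0+h^{-1/2-4\delta}(\wn{\p_3f}_3+h\wn{\nabla f}_3)\big)N(v),
\]
and \eqref{G4} follows from \eqref{G2} and \eqref{G3}.
\end{proof}

In particular, multiplication by $\nabla X$ and by $\A$ is bounded for the norm $N$.

\section{Estimates on Tangential Derivatives}

Let $\|\cdot\|_*$ be the norm dual to $N$ on $H_0^1$. Thus
\[
\|f\|_*+\|\p_3f\|_*+h\|\nabla f\|_*\ls\|f\|.
\]
In this section and the next, a bound of a function of time by a multiple of $\G$ or $\ve$ is understood after applying $\langle\cdot\rangle$. Put $\vr_\alpha=h^{\gamma+1-\omega(\alpha)}$, so that $N(\Ga^\alpha\eta)\ls\G\vr_\alpha$.

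By \eqref{comm}, the function $\C_\alpha=\Ga^\alpha u-\p_t\Ga^\alpha\eta$ is a linear combination of terms $\p_t\Ga^\beta\eta=h^2\T\Ga^\beta\eta$, where $\beta$ arises from $\alpha$ by deleting at least one $\T$. Hence
\begin{equation}\label{Cnaive}
\|\nabla\C_\alpha\|\ls\G h\vr_\alpha .
\end{equation}

\begin{lemma}\label{tan}
Let $1\le|\alpha|\le K$, $\vr=\vr_\alpha$ and $W=\Ga^\alpha w$. There is a field $V$, vanishing on $\p\Omega$ and with $\dv_\A V=0$, such that $E=\Ga^\alpha\eta-V$ satisfies
\begin{equation}\label{E}
N(E)+h^{-2}N(E_t)+h^{-2}\|E_{tt}\|\ls\G h^{\delta/2}\vr ,
\end{equation}
and
\begin{equation}\label{sys}
\begin{aligned}
V_{tt}-(\mu+\zeta)\Delta_\A V_t-\zeta\na\times W-\p_3^2V+\na\Ga^\alpha p&=F,\\
W_t+2\zeta W-\zeta\na\times V_t&=F',
\end{aligned}
\end{equation}
where
\begin{equation}\label{r}
r:=\|F\|_*+h^{-1}\|F'\|\ls\G h^{\delta/2}\vr+h^{-1}\|\nabla\C_\alpha\|.
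\end{equation}
In addition, $\wn p_{K-1}\ls\G h^{\gamma+1-\delta/2}$.
\end{lemma}

\begin{proof}
{\bf Step 1.} Apply the Lie derivatives along the letters of $\alpha$ to the identity
\[
dX_1\wedge dX_2\wedge dX_3-dx_1\wedge dx_2\wedge dx_3=0 .
\]
We obtain a vanishing sum of terms $d\Ga^{\alpha_1}z_1\wedge d\Ga^{\alpha_2}z_2\wedge d\Ga^{\alpha_3}z_3$. Here $z_i\in\{x_i,\eta_i\}$, at least one $z_i$ equals $\eta_i$, and the subwords $\alpha_i$ partition $\alpha$. In each term choose an $\eta$-factor with the longest word and remove its $d$, keeping the cyclic order. The sum of the resulting two-forms is closed and vanishes on $\p\Omega$. It corresponds to a field $\psi\in\V$, and we set $V=(\psi\cdot\nabla)X$. Then $\dv_\A V=\dv\psi=0$.

The terms whose chosen word is $\alpha$ contribute $\A^{\mathrm T}\Ga^\alpha\eta$ to $\psi$, and hence $\Ga^\alpha\eta$ to $V$. So $E$ is a sum of terms $f\,\Ga^\beta\eta$, where $\beta$ is a proper subword of $\alpha$. Each $f$ is a product of smooth functions of $x$ and factors $\nabla\Ga^{\beta'}\eta$ with $|\beta'|\le K/2$. If such a factor occurs, \eqref{G4} gains $h^{3\kappa}$. Otherwise a spatial letter has been deleted, because $\T x=0$, and we gain $h^\delta$. A time derivative gives a factor $h^{2-\delta/2}$. For $\p_t^2\Ga^\beta\eta$ we use \eqref{poin} and the bound on $u$ in \eqref{B1}. This proves \eqref{E}.

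{\bf Step 2.} We claim that for $|\beta|\le K$,
\begin{equation}\label{qb}
\big\|\Ga^\beta q+\p_t^2\Ga^\beta\eta-(\mu+\zeta)\Delta_\A\Ga^\beta u-\zeta\na\times\Ga^\beta w-\p_3^2\Ga^\beta\eta\big\|_*\ls\G h^{\delta/2}\vr_\beta .
\end{equation}
By \eqref{comm}, $[\Ga^\beta,\p_3^2]\eta$ is a sum of terms $D(cD'\Ga^{\beta'}\eta)$ and $cD'\Ga^{\beta'}\eta$, with $D,D'\in\{\p_3,\nabla\}$. At least one spatial letter is deleted in $\beta'$, and the number of $\nabla$'s is at most the number of deleted $Z$'s. So these terms are $O(\G h^\delta\vr_\beta)$ in $\|\cdot\|_*$.

Write $\Delta_\A u$ and $\na\times w$ in divergence form. Their commutators with $\Ga^\beta$ are sums of terms $\nabla f$ and $f$, where $f$ is a coefficient times $\nabla\Ga^{\beta'}u$ or $\Ga^{\beta'}w$, and $|\beta'|<|\beta|$. If no letter falls on $\A$, a spatial letter is deleted and \eqref{G1} gives $\|f\|\ls\G h^{1+\delta/2}\vr_\beta$. Otherwise we put the factor with the shorter word in $L^\infty$. Then \eqref{B1}, \eqref{G1} and \eqref{G3} give $\|f\|\ls\G h^{1+\kappa}\vr_\beta$.

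Finally, $\Ga^\beta u_t-\p_t^2\Ga^\beta\eta$ and $[\Ga^\beta,\p_t]w$ are $O(\G h^2\vr_\beta)$ in $L^2$, by \eqref{comm} and \eqref{B1}. This proves \eqref{qb}. The same bounds and \eqref{E} give the estimate of $F'$. By \eqref{qb} and \eqref{G1},
\begin{equation}\label{qd}
\|\Ga^\beta q\|_*\ls\G h^{-\delta/2}\vr_\beta\qquad(|\beta|\le K-1).
\end{equation}

{\bf Step 3.} Applying the Lie derivatives to $dp=q\cdot dX$ gives
\begin{equation}\label{lie}
\na\Ga^\alpha p=\Ga^\alpha q+\sum_{\alpha''\ne\emptyset}\A(\nabla\Ga^{\alpha''}X)^{\mathrm T}\Ga^{\alpha'}q ,
\end{equation}
where $\alpha',\alpha''$ partition $\alpha$. We show that the sum is $O(\G h^{\delta/2}\vr)$ in $\|\cdot\|_*$. Split $X=x+\eta$. For the part $x$ this follows from \eqref{qd}, since $\alpha''$ is then spatial. For the part $\eta$ with $|\alpha''|\le K/2$ it follows from \eqref{qd} and \eqref{G4}.

It remains to bound $\int\Ga^{\alpha'}q\cdot(\phi\cdot\nabla)f$ for $f=\Ga^{\alpha''}\eta$, $|\alpha'|<K/2$ and $\phi\in H_0^1$. Use \eqref{lag} to express $q$, and commute one $\p_3$ to the left. This gives $\Ga^{\alpha'}q=\p_3g+g'$, where $g$ is a smooth combination of subwords of $\alpha'$ applied to $\p_3\eta$. By Lemma \ref{gain},
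\[
h^{-1}|g|_0+h^{-1/2}\wn{\nabla g}_3+h^{-3/2}\wn{g'}_3\ls\G h^{4\kappa-\omega(\alpha')}.
\]
Integration by parts gives
\[
\int\p_3g\cdot(\phi\cdot\nabla)f=-\int g\cdot(\p_3\phi\cdot\nabla)f+\int\big((\phi\cdot\nabla)g+g\dv\phi\big)\cdot\p_3f .
\]
Applying \eqref{mul} to $g'\phi$ and $\phi\nabla g$, we bound the whole integral by
\[
\G h^{3\kappa-\omega(\alpha')}N(f)N(\phi)\ls\G h^{3\kappa}\vr\,N(\phi).
\]
Together with \eqref{E} and \eqref{qb}, this proves \eqref{r}.

For $|\alpha|\le K-1$, \eqref{qd} and \eqref{lie} give $\|\nabla\Ga^\alpha p\|_{H^{-1}}\ls\|\na\Ga^\alpha p\|_*\ls\G h^{-\delta/2}\vr_\alpha$. The mean of $\Ga^\alpha p$ vanishes if $\alpha$ has no spatial letter. Otherwise it is controlled by a shorter word after an integration by parts. Ne\v cas' inequality and induction on $|\alpha|$ give the bound on $p$.
\end{proof}

\begin{lemma}\label{top}
For $|\alpha|=K$ and $2\le T\le T_*$,
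\[
N(\Ga^\alpha\eta)+\|\nabla\Ga^\alpha u\|+\|\Ga^\alpha w\|\ls(\ve+\G h^{\delta/8})\vr_\alpha .
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} Consider \eqref{sys} for any nonempty word of length at most $K$. The field
\[
\widetilde V=(\psi_t\cdot\nabla)X=V_t-(V\cdot\na)u
\]
satisfies $\dv_\A\widetilde V=0$, and $N(\widetilde V-V_t)\ls h^{2+\kappa}N(V)$ by \eqref{G4}. Since $\|\na\times V_t\|\le\|\na V_t\|$,
\begin{equation}\label{coer}
(\mu+\zeta)\|\na V_t\|^2-2\zeta\int W\cdot\na\times V_t+2\zeta\|W\|^2\ge\mu\|\na V_t\|^2+\zeta\|W\|^2 .
\end{equation}
Test \eqref{sys} with $(\widetilde V,W)$ and use \eqref{coer}, without integrating in time. We get
\begin{equation}\label{pt}
\|\nabla V_t\|^2\ls(r+N(V))\big(N(V_t)+h^2N(V)\big)+h^2r^2+\|V_{tt}\|^2+\|W_t\|^2 .
\end{equation}
For a word $\beta$ of length $K-1$, \eqref{B1}, \eqref{Cnaive} and Lemma \ref{tan} give
\[
r+N(V)\ls\G\vr_\beta,\qquad N(V_t)+\|V_{tt}\|+\|W_t\|\ls\G h^{2-\delta/2}\vr_\beta .
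\]
Hence $\|\nabla\p_t\Ga^\beta\eta\|\ls\G h^{1-\delta/4}\vr_\beta$. For $|\alpha|=K$ this improves \eqref{Cnaive} by $h^{\delta/4}$, since the terms with two or more deleted letters already gain $h^{\delta/2}$. Therefore
\begin{equation}\label{rr}
r\ls\G h^{\delta/4}\vr_\alpha .
\end{equation}

{\bf Step 2.} Now let $|\alpha|=K$. The same test, with the time derivatives kept, gives
\begin{multline}\label{e1}
\frac d{dt}\Big(\tfrac12\|(V_t,\p_3V,W)\|^2+\int V_t\cdot(\widetilde V-V_t)\Big)+c\|(\nabla V_t,W)\|^2\\
\ls r^2+h^\kappa N(V)^2 .
\end{multline}
Next test the first equation of \eqref{sys} with $V$, and substitute $\zeta W=\frac12(\zeta\na\times V_t+F'-W_t)$. Since $|\A_t|\ls h^{2+\kappa}$, we obtain
\begin{multline}\label{e2}
\frac d{dt}\Big(\frac{\mu+\zeta}2\|\na V\|^2-\frac\zeta4\|\na\times V\|^2+\int V_t\cdot V+\frac12\int W\cdot\na\times V\Big)+\|\p_3V\|^2\\
\ls\|(\nabla V_t,W)\|^2+rN(V)+h^\kappa N(V)^2 .
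\end{multline}
Add a large multiple of \eqref{e1} to \eqref{e2}. This produces $\mathcal E\approx\|(\nabla V,V_t,W)\|^2$ with
\begin{equation}\label{e3}
\mathcal E'+c\|(\p_3V,\nabla V_t,W)\|^2\ls r^2+rN(V)+h^\kappa N(V)^2 .
\end{equation}
By \eqref{rr}, the mean of the right side on each dyadic interval is $O(\G^2h^{\delta/4}\vr_\alpha^2)$. This bound increases with $t$, because $\omega(\alpha)\ge K\delta/2\ge10$. Also $\mathcal E(1)\ls\ve^2$ by Section \ref{loc}. Integrating over $[1,T]$ and dividing by $T$ gives the assertion for $(V,V_t,W)$. The lemma follows from \eqref{Cnaive} and \eqref{E}.
\end{proof}

\section{Estimates on Normal Derivatives}

Extend $n$ smoothly to $\overline\Omega$, with $|n|=1$ in a collar of $\p\Omega$, and put $\p_n=n\cdot\nabla$ and $\mathfrak n=\A n$. The fields $\p_i-n_i\p_n$ are combinations of the fields $Z$. Outside the collar so are the $\p_i$ themselves, and there the estimates below follow directly from the tangential bounds. We therefore work in the collar.

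In this section $Zf$ stands for $f$ or any of its $Z$-derivatives. The symbol $\Q$ stands for smooth functions of $(x,\nabla\eta)$. With this notation,
\begin{equation}\label{split}
\begin{aligned}
\Delta_\A u&=|\mathfrak n|^2\p_n^2u+\Q\nabla Zu+\Q\nabla^2\eta\nabla u,\qquad\na\times w=\mathfrak n\times\p_nw+\Q Zw,\\
\p_3^2f&=n_3\p_n\p_3f+cZ\p_3f=n_3^2\p_n^2f+n_3c\nabla Zf+cZ\p_3f .
\end{aligned}
\end{equation}

\begin{lemma}\label{press}
We have
\[
\wn q_{K_1}+\langle\|\p_3^2\eta\|\rangle\ls\G h^{\gamma-3\delta/2},\qquad\wn{\nabla q}_{K_2}\ls\G h^{\gamma-d-\delta}.
\]
\end{lemma}

\begin{proof}
The constraints give $\mathfrak n\cdot\p_n\p_3\eta=\Q Z\p_3\eta$ and $\mathfrak n\cdot\p_nu=\Q Zu$. Differentiating the second, we get $\mathfrak n\cdot\p_n^2u=\Q\nabla Zu+\Q\nabla^2\eta\nabla u$. Multiply the momentum equation by $\mathfrak n$ and use \eqref{split} and $q=\mathfrak n\,\p_np+\Q Zp$. We find
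\begin{equation}\label{qf}
q=\Q\,\big(Zp,\ Z\p_3\eta,\ \nabla Zu,\ Zw,\ u_t,\ \nabla^2\eta\nabla u\big).
\end{equation}
By \eqref{B1} and Lemmas \ref{gain} and \ref{tan}, each entry is $O(\G h^{\gamma-3\delta/2})$ in $\wn\cdot_{K_1}$. Since $|\Q|_{K_2}\ls1$, the bound on $q$, and hence on $\nabla p$, holds up to order $K_2$. Then \eqref{emb} gives $|Zp|_{K/2}\ls\G h^{1/2-C\delta}$. By \eqref{G3}, all entries of \eqref{qf} are now $O(\G h^\kappa)$ in $|\cdot|_{K/2}$. So the terms in which more than $K_2$ letters fall on $\nabla\eta$ are $O(\G h^{\gamma+\kappa})$, and the bound on $q$ holds up to order $K_1$. The bound on $\p_3^2\eta$ follows from \eqref{lag} and \eqref{G2}.

Now differentiate \eqref{qf}. The term $\nabla Z\p_3\eta$ is $O(\G h^{\gamma-d-\delta})$. The terms $\nabla Zp$, $\nabla^2Zu$, $\nabla Zw$ and $\nabla u_t$ are $O(\G h^{1/2-C\delta})$. The remaining terms are $O(\G h^{-1/2+\kappa})$, as we see by putting $\nabla^2\eta$ and $\nabla u$ in $L^\infty$.
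\end{proof}

\begin{lemma}\label{nor}
For $j=1,2$ and $2\le T\le T_*$, the left side of \eqref{B1} is at most $C(\ve+\G h^{\delta/8})h^{\gamma+1-jd}$.
\end{lemma}

\begin{proof}
{\bf Step 1.} Let $|\alpha|\le K_j$, and put
\[
V=\p_n^{j+1}\Ga^\alpha\eta,\quad W=\p_n^j\Ga^\alpha w,\quad\C=\p_n^{j+1}\C_\alpha,\quad\vr=h^{\gamma+1-jd-\omega(\alpha)}.
\]
By \eqref{B1} at level $j-1$,
\begin{equation}\label{low}
\|\nabla^jZ\Ga^\alpha\eta\|+h^{-1}\|\nabla^{j-1}Z\p_3\Ga^\alpha\eta\|\ls\G h^\delta\vr .
\end{equation}
Apply $\p_n^{j-1}\Ga^\alpha$ to the momentum equation and $\p_n^j\Ga^\alpha$ to the equation for $w$. We claim that
\begin{equation}\label{ode}
\begin{aligned}
(\mu+\zeta)|\mathfrak n|^2(V_t+\C)+\zeta\,\mathfrak n\times W+n_3^2V&=R_1+n_3R_2,\\
W_t+2\zeta W-\zeta\,\mathfrak n\times(V_t+\C)&=R_3,
\end{aligned}
\end{equation}
with $\|R_2\|+h^{-1}\|(R_1,R_3)\|\ls\G h^{\delta/2}\vr$. We check each kind of term.

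The pressure goes into $R_1$, by Lemma \ref{press}. The remainders in the second line of \eqref{split} are bounded by \eqref{low}, and so is $[\p_n^{j-1},\p_3^2]\Ga^\alpha\eta$. The commutator $[\Ga^\alpha,\p_3^2]\eta$ was described in the proof of Lemma \ref{tan}. Its terms containing a $\nabla$ contribute $O(\G h^{1+\delta}\vr)$ to $R_1$. In a term $c\p_3^2\Ga^\beta\eta$ we write $\p_3^2=n_3\p_n\p_3+cZ\p_3$. The first part contributes $O(\G h^\delta\vr)$ to $R_2$, because a spatial letter has been deleted. The second part is bounded as in \eqref{low}.

The other linear terms have either fewer normal derivatives, or an extra time derivative, or the form $c\nabla^{j+1}\Ga^\beta u$ or $c\nabla^j\Ga^\beta w$ with a spatial letter deleted. They are $O(\G h^{1+\delta/2}\vr)$ by \eqref{B1} and \eqref{G1}. In the remaining nonlinear terms, $\nabla^{j+1}u$ and $\nabla^jw$ carry at most $K_j-1$ letters, so \eqref{G1} applies to them. For $j=1$ we put the factor with the shorter word in $L^\infty$. For $j=2$ we put $\nabla\eta$, $\nabla^2\eta$ and $\nabla u$ in $L^\infty$. By \eqref{G3} these terms are $O(\G h^{1+\kappa}\vr)$. This proves the claim.

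{\bf Step 2.} System \eqref{ode} has the structure of \eqref{sys}, without inertia and without constraint. The operators $\na$, $\na\times$ and $\p_3$ are replaced by $|\mathfrak n|$, $\mathfrak n\times$ and $n_3$. Accordingly, put
\[
N_0(V)=\|n_3V\|+h\|V\|,\qquad r=\|R_2\|+h^{-1}\|(R_1,R_3,\C)\|.
\]
Since $n_3V=\p_n^j\p_3\Ga^\alpha\eta+c\nabla^jZ\Ga^\alpha\eta$ up to lower-order terms, \eqref{B1} and \eqref{low} give $r+N_0(V)\ls\G\vr$. Multiplying \eqref{ode} by $(V_t,W)$ gives the analogue of \eqref{pt},
\[
\|V_t\|^2\ls(r+N_0(V))N_0(V_t)+h^2r^2+\|W_t\|^2 .
\]
For $|\alpha|<K_j$ we have $N_0(V_t)+\|W_t\|\ls\G h^{2-\delta/2}\vr$, and so $\|V_t\|\ls\G h^{1-\delta/4}\vr$. Apply this to the shorter words in $\C$. It follows that $r\ls\G h^{\delta/4}\vr$ for every $|\alpha|\le K_j$.

Next multiply by $(V_t,W)$ and by $V$, as in \eqref{e1} and \eqref{e2}. For a large constant $L$, the functional
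\[
\mathcal E=\int\Big(\frac{\mu+\zeta}2|\mathfrak n|^2|V|^2-\frac\zeta4|\mathfrak n\times V|^2+\frac12W\cdot(\mathfrak n\times V)\Big)+L\|(n_3V,W)\|^2
\]
is equivalent to $\|(V,W)\|^2$, and it satisfies
\[
\mathcal E'+c\|(n_3V,V_t,W)\|^2\ls r^2+rN_0(V)+h^\kappa N_0(V)^2 .
\]
The function $h^{\delta/4}\vr^2$ is a power of $1+t$ with exponent at least $-1/2$. So integration over $[1,T]$ gives
\[
N_0(V)+\|(V_t,W)\|\ls(\ve+\G h^{\delta/8})\vr .
\]
This controls the purely normal derivatives in \eqref{B1}, together with $\p_n^j\p_3\eta$. All other derivatives contain a $Z$ in place of a $\p_n$. They are $O(\G h^\delta\vr)$ by \eqref{low} and \eqref{G1}.
\end{proof}

\section{Estimates on the Lowest-order Norms}

Only words of bounded length occur in this section. At the price of one letter $\T$ and a factor $h^{-\delta}$, the previous bounds hold at each time $t\ge1$. For $t\le1$ we use Section \ref{loc}.

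We have $q=\nabla p-(\nabla\eta)^{\mathrm T}q$. Hence \eqref{red} gives, for $\psi\in\V$,
\begin{equation}\label{weak}
\nu\int\nabla u:\nabla\psi+\int\p_3\eta\cdot\p_3\psi=\ell_0(\psi)+\ell_1(\psi),
\end{equation}
where $\ell_0(\psi)=-\int(u_t+\frac12\nabla\times w_t)\cdot\psi$ and
\[
\ell_1(\psi)=-\frac12\int\big((\na-\nabla)\times w_t\big)\cdot\psi-\nu\int(\na u:\na\psi-\nabla u:\nabla\psi)+\int q\cdot(\psi\cdot\nabla)\eta .
\]
On $\p\Omega$ the matrix $\nabla\eta$ has rank at most one, so $\det\nabla X=1$ forces $\dv\eta=0$ there. We can therefore define $M=B(\dv\eta)$, and $\eta-M\in\V$.

We say that a functional on $\V$ has \emph{size} $a$ at time $t$ if it equals $\int F\cdot\p_3\psi$, with
\begin{equation}\label{size}
\|F\|\ls ah^{5/2},\qquad\|F\|_{B^{1/2}_{2,1}(\R^3)}\ls ah^{2+\kappa/2}.
\end{equation}

\begin{lemma}\label{null}
The functional $\ell_0$ has size $\G h^{1/4}$. The functionals $\ell_1$ and $\psi\mapsto\int\p_3M\cdot\p_3\psi$ have size $\G^2$, the latter with $F=\p_3M$. Moreover, $\|M\|_{H^1}+h^2\|M\|_{H^2}\ls\G^2h^{5/2}$.
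\end{lemma}

\begin{proof}
{\bf Step 1.} Suppose that
\begin{equation}\label{rule}
\|f\|\ls ah^{k},\qquad\|(f,\nabla f)\|\ls ah^{k'},\qquad k\ge5/2,\quad k+k'\ge4+\kappa .
\end{equation}
Then $\int f\cdot\p_3\psi$ and $\int f\cdot\psi$ have size $a$. To see this, extend $f$ to a compactly supported function. Take $F=f$ in the first case, and $F=-\chi\int_{-\infty}^{x_3}f$ with a cutoff $\chi$ in the second. Then use $\|F\|_{B^{1/2}_{2,1}}^2\ls\|F\|\|F\|_{H^1}$. In the second case it suffices to have \eqref{rule} for the extension in the norm of $L^2_{x_1,x_2}L^1_{x_3}$, because $W^{1,1}(\R)\subset L^2(\R)$.

We localize the integrands to an adapted chart. There $D$ denotes either slow derivative, $\p_{y_2}$ or $\p_{y_3}$. A term $\int f\cdot D\psi$ has size $a$ if $f$ and $\p_{y_2}f$ satisfy \eqref{rule}, as we see by integrating by parts in $y_2$.

Say that $f$ has \emph{type} $k$ if $\|f\|\ls\G h^{k-C\delta}$ and $\|f\|_{H^1}\ls\G h^{k-2-C\delta}$, and the same holds for $\p_{y_2}f$. By \eqref{poin}, \eqref{B1}, \eqref{G1} and Lemma \ref{press}, the types are as follows.
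\[
\begin{array}{c|c|c|c|c|c|c}
f&\nabla^2\eta&\nabla D\eta&\nabla\eta,\ \nabla^2u,\ q&D\eta,\ \nabla Du&\nabla u,\ \nabla w_t,\ u_t&Du\\\hline
k&-1/2&1/2&3/2&5/2&7/2&9/2
\end{array}
\]
For every entry other than $q$, $\nabla w_t$ and $u_t$, one of the two bounds holds with an extra factor $h^{4\kappa}$, by \eqref{G2}. Multiplication by $\Q$ preserves the type and this gain, by \eqref{G3}. Criterion \eqref{rule} now gives the assertion on $\ell_0$, and it handles the first term of $\ell_1$.

Let $f_1,f_2$ have types $k_1,k_2$ with $k_1+k_2=4$, and let $f_2$ have the gain. Extend both by reflection in the $(y_1,y_3)$-plane, which commutes with $\p_{y_2}$. The one-dimensional Sobolev inequality gives
\[
\sup_{y_1,y_2}\|f_i\|_{L^2_{y_3}}^2\ls\|(f_i,\p_{y_2}f_i)\|\,\|(f_i,\p_{y_2}f_i)\|_{H^1}.
\]
So in $L^2_{y_1,y_2}L^1_{y_3}$ the product $f_1f_2$ is $O(\G^2h^{3+2\kappa-C\delta})$, and its gradient is $O(\G^2h^{1-C\delta})$. We conclude that
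\begin{equation}\label{pair}
\int\Q f_1f_2\,\psi\quad\text{has size }\G^2 .
\end{equation}

{\bf Step 2.} In the chart, the viscous term is $\sum_{i,l}\int G^{il}\p_{y_i}u\cdot\p_{y_l}\psi\,dy$. Each $G^{il}$ is a smooth multiple of $\na y_i\cdot\na y_l-\nabla y_i\cdot\nabla y_l$. It is thus a polynomial in $\nabla\eta$ without constant term. The terms $G^{il}\nabla u$ satisfy \eqref{rule} with $a=\G^2$, $k=7/2$ and $k'=3/2$. This settles $l=2,3$.

For $l=1$ we use that $\na y_1$ is a fixed smooth multiple of $\p_{y_2}X\times\p_{y_3}X$. Hence $G^{11}$ is a polynomial in $D\eta$ alone. Integrate by parts in $y_1$. Apart from terms of the kind just treated, we obtain the products
\[
(\nabla D\eta)(\nabla u),\qquad(D\eta)(\nabla^2u),\qquad(\nabla^2\eta)(Du),\qquad(\nabla\eta)(\nabla Du),
\]
with coefficients $\Q$. In each product the types add up to $4$, so \eqref{pair} applies.

{\bf Step 3.} Let $\psi^i=|\det\nabla_yx|\,\psi\cdot\nabla y_i$, so that $\sum_i\p_{y_i}\psi^i=0$. The localized pressure term is $\sum_i\int\chi\,(q\cdot\p_{y_i}\eta)\,\psi^i\,dy$. For $i=2,3$ we apply \eqref{pair} to $q$ and $D\eta$.

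For $i=1$, extend $f=\chi\,q\cdot\p_{y_1}\eta$ by zero. Both $f$ and $\p_{y_2}f$ are $O(\G^2h^{3/2+3\kappa})$ in $L^2$ and $O(\G^2h^{3-C\delta})$ in $L^1$. They are therefore $O(\G^2h^{5/2})$ in $L^{6/5}\subset H^{-1}$. Let $\varphi=(1-\Delta_y)^{-1}f$. Then $\varphi$, $\nabla\varphi$ and $\p_{y_2}\nabla\varphi$ satisfy \eqref{rule} with $a=\G^2$. For a cutoff $\chi'$ equal to $1$ on the support of $\chi$,
\[
\int f\psi^1=\int\varphi\,\chi'\psi^1+\int\nabla_y\varphi\cdot\nabla_y(\chi'\psi^1).
\]
Since $\p_{y_1}\psi^1=-\p_{y_2}\psi^2-\p_{y_3}\psi^3$, only $\psi$ and $D\psi$ occur on the right. So this term has size $\G^2$.

{\bf Step 4.} Expand $\det\nabla_yX=\det\nabla_yx$. It shows that $g=\dv\eta$ is a sum of quadratic and cubic monomials in $\nabla_y\eta$, each with at most one factor $\p_{y_1}\eta$. We have $\|D\eta\|_{L^\infty}\ls\G h^{1+4\kappa}$, by \eqref{G3} for $\p_{y_3}$ and by \eqref{poin} and \eqref{emb} for $\p_{y_2}$. It follows that $\|g\|\ls\G^2h^{5/2+\kappa}$ and $\|\nabla g\|\ls\G^2h^{1/2}$. Using \eqref{B2}, we also get
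\[
\|\p_3g\|\ls\|D\eta\|_{L^\infty}\|\nabla\p_3\eta\|+\|\nabla\eta\|_{L^\infty}\|(D\eta,\p_3D\eta)\|\ls\G^2h^{3/2+\kappa}.
\]
The assertions on $M$ follow from \eqref{bog} and \eqref{rule}.
\end{proof}

\begin{lemma}\label{base}
Let $T_0\ge2$, let $\ve$ be small depending on $T_0$, and put $a=C(T_0)\ve+\G h(T_0)^{1/4}+\G^2$. Then for $0\le t\le T_*$,
\[
N(\eta)\ls ah^{\gamma+1},\qquad\|\nabla\eta\|_{H^\sigma}\ls ah^{\gamma-\sigma},
\]
with implicit constants independent of $T_0$.
\end{lemma}

\begin{proof}
Let $\xi=\Pi\eta$, so that $\eta=\xi+(1-\Pi)M$. By \eqref{weak},
\[
\nu\xi_t+A\xi=SF+A\Pi M,\qquad\xi(0)=SF_0 .
\]
Here $F$ satisfies \eqref{size}, by Section \ref{loc} for $t\le T_0$ and by Lemma \ref{null} for $t\ge T_0$. The field $F_0$ is a cut-off vertical primitive of an extension of $\Delta\eta_0$, so $\|F_0\|_{H^1}\ls\ve$.

By \eqref{size}, $\int_0^{T_*}\|F\|_{H^{1/2}}\,dt\ls a$ and $\|F\|_{H^\sigma}\ls ah^{5/2-\sigma}$. We apply Duhamel's formula and Lemma \ref{semi}. For the initial term and on $[0,t/2]$ we take $s=1/2-\delta=\gamma-1$. On $[t/2,t]$ we take $s=0$ or $s=\sigma$. This gives
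\begin{align*}
N(\xi)&\ls ah^{\gamma+1}+ah^{5/2}\int_{t/2}^t\frac{d\tau}{1+t-\tau}+a\int_0^t\frac{h(\tau)^{5/2}\,d\tau}{(1+t-\tau)^{3/2}}\ls ah^{\gamma+1},\\
\|\nabla\xi\|_{H^\sigma}&\ls ah^{\gamma-\sigma}+ah^{5/2-\sigma}\int_{t/2}^t\frac{d\tau}{(1+t-\tau)^{1/2}}+a\int_0^t\frac{h(\tau)^{5/2-2\sigma}\,d\tau}{1+t-\tau}\ls ah^{\gamma-\sigma}.
\end{align*}
The term $(1-\Pi)M$ obeys the same bounds, by Lemma \ref{null}.
\end{proof}

\section{Synthesis and Finalization}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $m$ as in Section \ref{loc} for $k=K+10$, and let $T_0\ge2$. For $T\le T_0$, the bounds \eqref{B1} and \eqref{B2} hold with $C(T_0)\ve$ in place of $\G$.

Let $T\ge T_0$. Lemma \ref{nor} bounds \eqref{B1} for $j=1,2$. Lemmas \ref{press} and \ref{base} bound \eqref{B2}. For $j=0$, Lemma \ref{top} bounds the words of length $K$. The shorter words applied to $\nabla u$ and $w$ are bounded by \eqref{G1}. For $f=\p_3\eta$ and $f=h\nabla\eta$, inequality \eqref{int} and Young's inequality bound $\wn f_K$ by $\wn f_0$ and the words of length $K$. The term $\wn f_0$ is bounded by Lemma \ref{base}. Altogether,
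\[
\G\le C(T_0)\ve+C\big(h(T_0)^{\delta/8}+\G\big)\G ,
\]
where $C$ does not depend on $T_0$ or $T_*$.

Fix $T_0$ with $Ch(T_0)^{\delta/8}\le1/4$. Then $\G\le2C(T_0)\ve$ whenever $\G$ is small. Since $\G$ is continuous in $T_*$, for small $\ve$ we have $\G\ls\ve$ throughout the lifespan. By \eqref{B1}, the norm $\|\eta\|_{H^3}+\|(u,w)\|_{H^2}$ stays bounded on finite intervals, so the solution is global. Estimate \eqref{L2} follows from Lemma \ref{base}, \eqref{G1} and the Sobolev inequality in time. Estimate \eqref{Linf} follows from \eqref{G3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
{\bf Step 1.} Let $\rho=|(x_1,x_2)|$, and let $e$ be the azimuthal unit vector. Take $f=\varphi(\rho,x_3)e$, where $\varphi\ge0$ is smooth, compactly supported in $\Omega\cap\{\rho>1/2,\ x_3>0\}$, and $\varphi(1,1)>0$. On each vertical chord of $\Omega$ solve $-\p_3^2v=\varphi$ with zero end values, and put $\theta=ve$.

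After a cutoff in $\rho$ that vanishes near $\rho=1$, the field $\theta$ belongs to $\V$. So $\p_3\theta$ lies in the closure of $\p_3\V$. Also $\int\p_3\theta\cdot\p_3\psi=\int f\cdot\psi$ for all $\psi\in\V$.

As $\rho\uparrow1$ the upper chord tends to $(0,\sqrt3)$. As $\rho\downarrow1$ the chord tends to $(-\sqrt3,\sqrt3)$. On $(0,\sqrt3)$ the difference $v(1+,\cdot)-v(1-,\cdot)$ is affine, zero at $\sqrt3$ and positive at $0$. Hence both $\theta$ and $\p_3\theta$ jump across the cylinder $\rho=1$.

{\bf Step 2.} Let $\chi\in C_c^\infty(-1,0)$ have integral $1$. Solve \eqref{lag} on $[-1,0]$ from zero data, with the force $\ve\chi(t)f$ added to the momentum equation. At $t=0$ we obtain smooth compatible data, of size $O(\ve)$ in any prescribed $H^m$. Continue the solution by Theorem \ref{main}, with $\delta<\vartheta$. Then $\G\ls\ve$. Put
\[
\Theta=\int_{-1}^\infty(\eta-M)\,dt .
\]
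This integral converges in the norm $\|\p_3\cdot\|$, so $\p_3\Theta$ lies in the closure of $\p_3\V$.

Integrate \eqref{weak}, with the force included, over $(-1,\infty)$. The first term and $\ell_0$ are time derivatives, and they contribute nothing by \eqref{L2}. The nonlinear terms are bounded by Lemma \ref{null} for $t\ge1$, and they are $O(\ve^2)$ in smooth norms for $t\le1$. We obtain
\[
\int\p_3(\Theta-\ve\theta)\cdot\p_3\psi=\int F\cdot\p_3\psi\quad(\psi\in\V),\qquad\|F\|_{B^{1/2}_{2,1}}\ls\ve^2 .
\]
By Lemma \ref{res} with $\lambda=0$ and \eqref{poin}, both $\Theta-\ve\theta$ and $\p_3(\Theta-\ve\theta)$ are $O(\ve^2)$ in $B^{1/2}_{2,\infty}$.

{\bf Step 3.} Let $O\Subset\Omega$ be a small ball centered at $(1,0,1)$, and consider the seminorm
\[
[g]=\limsup_{\tau\to0^+}\tau^{-1/2}\|g(\cdot+\tau e_1)-g\|_{L^2(O)} .
\]
It is bounded by the $B^{1/2}_{2,\infty}$ norm. It vanishes on smooth functions, and hence on $H^{1/2}(\Omega)$. By Step 1 it is positive on $\theta$ and on $\p_3\theta$. So for small $\ve$, neither $\Theta$ nor $\p_3\Theta$ belongs to $H^{1/2}(\Omega)$. By Lemma \ref{null}, $M$ and $\p_3M$ are in $L^1_tH^{1/2}$. Therefore
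\begin{equation}\label{div}
\int_0^\infty\|\eta\|_{H^{1/2}}\,dt=\int_0^\infty\|\p_3\eta\|_{H^{1/2}}\,dt=\infty .
\end{equation}

Since $\tilde b-e_3=\p_3\eta\circ X^{-1}$ and $X$ is uniformly bi-Lipschitz, this proves the first assertion. If $\tilde b$ were bounded in $H^3$, then
\[
\|\tilde b-e_3\|_{H^{1/2}}\ls\|\tilde b-e_3\|^{5/6}\ls(1+t)^{-25/24+\delta}
\]
would be integrable, which it is not. Finally, suppose that $\|\p_3\eta\|=O(t^{-5/4-\vartheta})$. Then by \eqref{poin} and Lemma \ref{base},
\[
\|\eta\|_{H^{1/2}}^2\ls\|\p_3\eta\|\|\nabla\eta\|=O(t^{-2-\vartheta+\delta/2}),
\]
which contradicts \eqref{div}.
\end{proof}

\end{document}
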